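\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Hac}{H_{\mathrm{ac}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator*{\avg}{avg}

\title[Pairwise independent joinings]{Pairwise independent joinings of automorphisms of small rank, multiplicity or complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every pairwise independent self-joining of a weakly mixing automorphism of positive local rank is the product measure. This solves the problem of del Junco and Rudolph for all systems of finite rank, interval exchanges included, and answers a question of Thouvenot on rank one. We reach the same conclusion for automorphisms which are mixing of all orders and have either finite spectral multiplicity or polynomial complexity. As a consequence, the multiple ergodic averages of every weakly mixing system of finite rank converge almost everywhere.
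\end{abstract}

\maketitle

\section{Introduction}

An automorphism $T$ of a nonatomic standard Borel probability space $(X,\mathscr A,\mu)$ has rank one if a sequence of Rokhlin towers approximates every measurable set. It has finite rank if a bounded number of towers is needed at each stage, and positive local rank if single towers do the job on a fixed proportion of the space. Ergodic interval exchanges and primitive substitution systems have finite rank, and finite rank implies positive local rank (see~\cite{Fe}). The best known example is Chacon's automorphism, which has minimal self-joinings~\cite{DRS}. Starting from this fact, Janvresse, Prikhod'ko, de la Rue and Ryzhikov~\cite{JPRR} found all weak limits of the powers of its Koopman operator $\hat T$. Such limits are a standard tool for the joinings of non-mixing systems. However, every weak limit of $\hat T^{k}$ with $|k|\to\infty$ vanishes on the absolutely continuous part of the spectrum, and this is the part on which the following problem depends.

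We say that $T$ is \emph{pairwise independently determined} (PID) if every pairwise independent self-joining of $T$, of any order, is the product measure. Del Junco and Rudolph~\cite{DR} asked whether each weakly mixing automorphism of zero entropy is PID; see also~\cite{JR}. Host~\cite{Ho} proved this when the spectrum is singular. Ryzhikov~\cite{Ry93}, extending Kalikow's theorem~\cite{Ka}, proved it for mixing automorphisms of finite rank. Without mixing the question has been open even in rank one: Thouvenot asked whether a mildly mixing rank-one automorphism is PID (see~\cite[\S9]{Ry12}). It cannot be reduced to minimal self-joinings, as Chaika and Robertson~\cite{CR} have shown. For mixing automorphisms PID implies mixing of all orders. Converse statements are known when the self-joinings of order two are severely restricted; we refer to~\cite{Ry24,Ry26} for these and for the work on mixing automorphisms of positive local rank. The recent preprint~\cite{OA} proves that mixing implies mixing of all orders.

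Our main result is Theorem~\ref{thm:main}. It says that \emph{every weakly mixing automorphism of positive local rank is PID}, and that \emph{an automorphism which is mixing of all orders is PID if it has finite spectral multiplicity or polynomial complexity}. By~\cite{OA}, mixing is enough in the second statement; none of our proofs uses that preprint. The first statement answers Thouvenot's question. It also gives the almost everywhere convergence of multiple ergodic averages for all weakly mixing systems of positive local rank. The problem for arbitrary systems of zero entropy is not settled here.

In place of weak limits we use a Bessel inequality for joinings, proved in Section~\ref{sec:bessel}. It shows that, in positive local rank, an ergodic joining with an arbitrary ergodic system is a finite extension of that system unless it vanishes on the absolutely continuous part. Section~\ref{sec:four} recalls the reduction to a self-joining of order four, which by Host's theorem involves only this part. In Section~\ref{sec:profile} we follow two orbits which start in the base of a tower and later separate. By the Bessel inequality, their local correlation has to skip an interval of values. On the other hand, the self-joining of order four represents this correlation by an absolutely convergent Fourier series, which cannot skip an interval (Proposition~\ref{prop:rank}). Section~\ref{sec:products} treats multiplicity and complexity by counting dimensions, and Section~\ref{sec:main} collects the results.

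\section{Joinings and the absolutely continuous spectrum}
\label{sec:bessel}

\subsection{Spectral measures and towers}

Functions on $X$ are real valued. The diagonal action on $X^r$ is also denoted by $T$, and $\hat Tf:=f\circ T$. The symbol $\avg$ denotes an average over a finite set of integers. Let $\sigma_f$ be the spectral measure of $f$ on $\TT=\RR/\ZZ$, and let $\Hac$ be the space of all $f\in L^2(\mu)$ for which $\sigma_f$ is absolutely continuous. We say that $f$ has \emph{density at most $M$} if $\sigma_f\le M\,\mathrm{Leb}$. In this case
\begin{equation}\label{eq:frame}
\Bigl\|\sum_j c_j\hat T^jf\Bigr\|^2\le M\sum_jc_j^2,
\qquad
\sum_{j\in\ZZ}\langle \hat T^jf,g\rangle^2\le M\|g\|^2
\end{equation}
for all $(c_j)\in\ell^2(\ZZ)$ and $g\in L^2(\mu)$. Functions of bounded density are dense in $\Hac$.

An ergodic automorphism $T$ has \emph{positive local rank} if there are $\beta>0$, sets $F_n$ and heights $h_n\to\infty$ with the following properties. The levels $T^jF_n$, $0\le j<h_n$, are disjoint, $h_n\mu(F_n)\ge\beta$, and for every $f\in L^2(\mu)$
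\begin{equation}\label{eq:tower}
\sum_{0\le j<h_n}\int_{T^jF_n}|f-f_{n,j}|^2\,d\mu\longrightarrow0,
\end{equation}
where $f_{n,j}$ is the mean of $f$ on $T^jF_n$. Expanding in a basis extends~\eqref{eq:tower} to functions with values in a separable Hilbert space. Put $\mu_n:=\mu(\,\cdot\mid F_n)$. If $I$ is an interval of integers whose length is a multiple of $h_n$, then
\begin{equation}\label{eq:dom}
\avg_{s\in I}\,T^s_*\mu_n\le\mu/\beta .
\end{equation}
We often write $h$ for $h_n$, and we set $\ell:=\lfloor h/2\rfloor$.

\subsection{A Bessel inequality for ergodic joinings}

Let $\rho$ be an ergodic joining of $T$ with an ergodic system $(Y,\nu,S)$. Its conditional measures $\rho_y$ on $X$ are either almost surely uniform on a fixed finite number $N(\rho)$ of points, or almost surely nonatomic. In the second case we put $N(\rho):=\infty$. The next proof reads an ergodic joining along the towers, an idea which goes back to King~\cite{Ki88}; see also~\cite{Ry26}.

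\begin{theo}\label{thm:bessel}
Let $T$ have positive local rank, let $(Y,\nu,S)$ be ergodic, let $u\in L^2(\mu)$ have density at most $M$, and let $v\in L^2(\nu)$. Then
\[
\sum_\rho N(\rho)\Bigl(\int u\otimes v\,d\rho\Bigr)^2\le\frac{8M}{\beta^3}\,\|v\|^2,
\]
where $\rho$ runs over all ergodic joinings of $T$ and $S$, and $\infty\cdot0=0$.
\end{theo}

\begin{proof}
For $f\in L^2(\mu)$, $g\in L^2(\nu)$, $0\le j\le h-\ell$ and $y\in Y$, put
\[
\Gamma_n^{f,g}(j,y):=\avg_{0\le i<\ell}f_{n,j+i}\,g(S^iy).
\]
Give the set of pairs $(j,y)$ the product $m$ of counting measure and $\nu$. We have
\[
\ell\mu(F_n)\,\Gamma_n^{u,v}(j,y)=\Bigl\langle\hat T^ju,\ \sum_{0\le i<\ell}v(S^iy)\ind{T^iF_n}\Bigr\rangle .
\]
Applying~\eqref{eq:frame} and integrating in $y$, we get
\begin{equation}\label{eq:upper}
\int(\Gamma_n^{u,v})^2\,dm\le\frac{M\|v\|^2}{\ell\mu(F_n)}\le\frac{2M}{\beta}\|v\|^2+o(1).
\end{equation}

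For each ergodic joining $\rho$ and all $f,g$,
\begin{equation}\label{eq:generic}
\int\Bigl|\Gamma_n^{f,g}(j,y)-\int f\otimes g\,d\rho\Bigr|\,\rho_y(T^jF_n)\,dm(j,y)\longrightarrow0 .
\end{equation}
Indeed, the left side is an integral with respect to $\rho$ over the pairs $(x,y)$ with $x$ in some level $j\le h-\ell$. By~\eqref{eq:tower} we may replace $f_{n,j+i}$ by $f(T^ix)$, and then the ergodic theorem in $L^1(\rho)$ applies.

Take distinct ergodic joinings $\rho^1,\dots,\rho^r$. Fix a finite family of pairs $(f,g)$ which contains $(u,v)$ and whose integrals distinguish these joinings. Let $G_{n,i}$ be the set where $|\Gamma_n^{f,g}-\int f\otimes g\,d\rho^i|\le\eps$ for all pairs in the family. For small $\eps$ the sets $G_{n,1},\dots,G_{n,r}$ are disjoint. The levels $j\le h-\ell$ have total measure at least $\beta/2$. So~\eqref{eq:generic} and the Cauchy--Schwarz inequality give
\[
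\frac{\beta^2}{4}-o(1)\le m(G_{n,i})\int\rho^i_y(T^jF_n)^2\,dm(j,y).
\]
The last integral is at most the probability that two points, drawn independently from $\rho^i_y$ with $y$ of law $\nu$, lie in a common level. Let $\xi$ be a finite partition of $X$. By~\eqref{eq:tower}, after removing a set of measure $o(1)$, each level is contained in an atom of $\xi$. The upper limit of the integral is thus at most the probability that the two points lie in a common atom. Refining $\xi$ bounds it by $1/N(\rho^i)$. Hence $\liminf m(G_{n,i})\ge N(\rho^i)\beta^2/4$, and~\eqref{eq:upper} yields
\[
\sum_{i=1}^rN(\rho^i)\Bigl(\Bigl|\int u\otimes v\,d\rho^i\Bigr|-\eps\Bigr)_+^2\le\frac{8M}{\beta^3}\|v\|^2 .
\]
Now let $\eps\to0$.
\end{proof}

Approximation by functions of bounded density gives the form we shall use.

\begin{corollary}\label{cor:finite}
Let $T$ and $S$ be as above, $u\in\Hac$, $v\in L^2(\nu)$ and $\delta>0$. Only finitely many ergodic joinings $\rho$ satisfy $|\int u\otimes v\,d\rho|\ge\delta$, and each of them has $N(\rho)<\infty$.
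\end{corollary}

\section{Self-joinings of order four}
\label{sec:four}

In this section $T$ is any weakly mixing automorphism.

\subsection{Reduction to order four}

Call a self-joining $\lambda$ on $X^4$ \emph{exotic} if it is ergodic, any three coordinates are independent, and $\int u^{\otimes4}\,d\lambda>0$ for some function of the form $u=\ind A-\mu(A)$. The following reduction is due to King~\cite{Ki92} and Ryzhikov~\cite{Ry94}. We include the short proof.

\begin{lemma}\label{lem:reduction}
If $T$ has no exotic self-joining, then every pairwise independent joining of $T$ with two arbitrary automorphisms is the product measure, and $T$ is PID.
\end{lemma}

\begin{proof}
Let $\rho$ be a pairwise independent joining on $X\times Y\times Z$ which is not the product. Then $v:=\EE_\rho[u\mid y,z]$ is nonzero for some $u=\ind A-\mu(A)$. Take independent points $y_1,y_2\in Y$ and $z_1,z_2\in Z$. Given these, draw four independent points $x_{ij}$ with laws $\rho(\,\cdot\mid y_i,z_j)$. Their joint law is a self-joining of $T$. Given only $(y_1,z_1)$, the points $x_{11},x_{12},x_{21}$ are independent and the last two have law $\mu$. By symmetry, any three of the $x_{ij}$ are independent. Since $\mu^{\otimes3}$ is ergodic, this remains true in almost every ergodic component. Moreover,
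\[
\EE\prod_{i,j}u(x_{ij})=\iint\Bigl(\int v(y_1,z)v(y_2,z)\,dz\Bigr)^2dy_1\,dy_2>0,
\]
so some component is exotic. This proves the first assertion. PID follows by induction on the order $r$, grouping the coordinates as $x_1$, $x_2$ and $(x_3,\dots,x_r)$.
\end{proof}

\subsection{A consequence of Host's theorem}

Given an exotic $\lambda$, put
\[
\Lambda(f_1,f_2,f_3,f_4):=\int f_1\otimes f_2\otimes f_3\otimes f_4\,d\lambda .
\]
Let $J_i:L^2(\mu)\to L^2(\mu^{\otimes3})$ send a function of the $i$-th coordinate to its conditional expectation given the other three. It is a contraction which intertwines the Koopman operators, and $J_i^*$ is the conditional expectation given the $i$-th coordinate. In particular $|\Lambda(f_1,f_2,f_3,f_4)|\le\prod_i\|f_i\|$.

We need the theorem of harmonic analysis at the heart of~\cite{Ho}; see also~\cite[\S4]{Ry24}. \emph{Let $\tau$ be a finite positive measure on $\{\alpha\in\TT^3:\alpha_1+\alpha_2+\alpha_3=0\}$. If each of its three two-dimensional marginals is absolutely continuous with respect to a product of finite measures, then each one-dimensional marginal is the sum of a discrete and an absolutely continuous measure.} Host's own application of it proves the following.

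\begin{lemma}\label{lem:host}
If $f$ has mean zero and $\sigma_f$ is singular, then $J_if=0$. Equivalently, $J_i^*\psi\in\Hac$ for every $\psi\in L^2(\mu^{\otimes3})$ of mean zero.
\end{lemma}

\begin{proof}
Take $i=1$, $g\in L^2(\mu)$ and $g'\in L^2(\mu^{\otimes2})$. The numbers
\[
\int\hat T^{n_1}f\otimes\hat T^{n_2}g\otimes\hat T^{n_3}g'\,d\lambda
=\langle J_1f,\hat T^{n_2-n_1}g\otimes\hat T^{n_3-n_1}g'\rangle
\]
are the Fourier coefficients of a complex measure $\tau$ on the above subgroup. Its projection on the last two coordinates is absolutely continuous with respect to $\sigma_g\otimes\sigma_{g'}$. By pairwise independence the other two projections have the analogous property. These projections are injective on the subgroup, so the same holds for $|\tau|$. The first marginal of $|\tau|$ is absolutely continuous with respect to $\sigma_f$, which is singular and, by weak mixing, continuous. Thus $\tau=0$ and $J_1f=0$.
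\end{proof}

\section{Correlation profiles in positive local rank}
\label{sec:profile}

\subsection{Values of absolutely convergent Fourier series}

An absolutely convergent Fourier series on a connected compact group has a connected range. We need an asymptotic form of this remark. Write $e(\theta):=e^{2\pi i\theta}$. For a function $\Phi(s)=\sum_ja_je(js/q)$ on $\ZZ/q\ZZ$, put $\|\Phi\|_A:=\sum_j|a_j|$.

\begin{lemma}\label{lem:connected}
Let $q_n\to\infty$, and let $\Phi_n:\ZZ/q_n\ZZ\to\RR$ satisfy
\[
\|\Phi_n\|_A\le M,\qquad \max_s|\Phi_n(s+1)-\Phi_n(s)|\to0 .
\]
Let $I_n$ be intervals with $cq_n\le|I_n|\le q_n$, where $c>0$. Then every weak limit of the laws of $\Phi_n(s)$, for $s$ uniform in $I_n$, has connected support.
\end{lemma}

\begin{proof}
We may assume $I_n=[0,\ell_n)$. Write $\Phi_n(s)=\sum_{j\ge1}a_{n,j}e(\alpha_{n,j}s)$, with $|\alpha_{n,j}|\le1/2$ and $|a_{n,1}|\ge|a_{n,2}|\ge\cdots$. Then $\sum_{j>d}|a_{n,j}|^2\le M^2/d$, so the terms with $j>d$ have mean square at most $M^2/(cd)$ on $I_n$. Pass to a subsequence along which $a_{n,j}\to a_j$ for all $j$. We have $\sum|a_j|\le M$. Let $\mathcal J:=\{j:a_j\ne0\}$. Since $|a_{n,j}|\,|e(\alpha_{n,j})-1|\to0$, we have $\alpha_{n,j}\to0$ for $j\in\mathcal J$.

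We may also assume that, for each finitely supported integer vector $m=(m_j)_{j\in\mathcal J}$, the numbers $\ell_n\sum_jm_j\alpha_{n,j}$ have a limit $\xi(m)\in[-\infty,\infty]$. The vectors with a finite limit form a subgroup $G$ with torsion-free quotient. Its annihilator $G^\perp\subset\TT^{\mathcal J}$ is therefore connected. As $\RR$ is divisible, there are real numbers $\xi_j$ with $\xi(m)=\sum_jm_j\xi_j$ on $G$. Since $\sum_jm_j\alpha_{n,j}\to0$,
\[
\avg_{s\in I_n}e\Bigl(s\sum_jm_j\alpha_{n,j}\Bigr)\longrightarrow
\begin{cases}\int_0^1e(\theta\,\xi(m))\,d\theta&\text{if }m\in G,\\ 0&\text{otherwise.}\end{cases}
\]
So the law of $(\alpha_{n,j}s)_{j\in\mathcal J}$ in $\TT^{\mathcal J}$ converges to that of $(\theta\xi_j)_j+\zeta$, with $\theta$ uniform in $[0,1]$ and $\zeta$ independent and uniform in $G^\perp$. This law has compact connected support. By the tail estimate, the limit law of $\Phi_n$ is its image under the continuous map $p\mapsto\sum_ja_je(p_j)$.
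\end{proof}

\subsection{A family of Markov kernels}

For the rest of this section, $T$ is weakly mixing of positive local rank, and we suppose that it has an exotic self-joining $\lambda$, with $\Lambda(u,u,u,u)>0$. The coordinates are called $(x,y,w,z)$. Set
\[
\varphi:=u\otimes u\otimes u,\qquad f:=J_1^*\varphi,\qquad V:=J_1f,\qquad a:=\|V\|^2 .
\]
We take Borel versions of these functions, bounded by $1$. Since $\langle f,u\rangle>0$ and $\langle V,\varphi\rangle=\|f\|^2$, we have $0<a\le1$. By Lemma~\ref{lem:host}, $f\in\Hac$. Corollary~\ref{cor:finite}, applied with $Y=X^3$, shows that $\lambda(dx\mid y,w,z)$ is uniform on a finite number $N_1$ of points. In the same way $\lambda(dz\mid x,y,w)$ is uniform on a finite number $N_4$ of points. Put $N:=N_1N_4$.

For $\omega=(y,y',w)\in X^3$, define a Markov kernel on $X$ by
\[
Q_\omega(x,dx'):=\int\lambda(dx'\mid y',w,z)\,\lambda(dz\mid x,y,w).
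\]
Families of this kind underlie Ryzhikov's induced joinings~\cite{Ry97}. For $\mu^{\otimes3}$-almost every $\omega$ and $\mu$-almost every $x$:
\begin{itemize}
\item[(Q1)] $Q_\omega$ preserves $\mu$;
\item[(Q2)] $Q_{T\omega}(Tx,\cdot)=T_*Q_\omega(x,\cdot)$;
\item[(Q3)] the values of the measure $Q_\omega(x,\cdot)$ are multiples of $1/N$.
\end{itemize}
Property (Q1) holds because, given the two middle coordinates, each outer coordinate has law $\mu$. All pairs $(x,\omega)$ below have laws absolutely continuous with respect to $\mu^{\otimes4}$, so the exceptional sets play no role.

Write $V_y:=V(y,\cdot,\cdot)\in L^2(\mu^{\otimes2})$ and $K(y,y'):=\langle V_y,V_{y'}\rangle$. Then $|K|\le1$, and the definitions give
\begin{equation}\label{eq:K}
\iint f(x)\,Q_\omega f(x)\,d\mu(x)\,d\mu(w)=K(y,y').
\end{equation}
Let $(e_i)$ be an orthonormal basis of $L^2(\mu^{\otimes2})$ and put $g_i(y):=\langle V_y,e_i\rangle$. Then $g_i=J_2^*(f\otimes e_i)$, so by Lemma~\ref{lem:host}
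\begin{equation}\label{eq:gi}
K=\sum_ig_i\otimes g_i,\qquad g_i\in\Hac,\qquad\sum_i\|g_i\|^2=a .
\end{equation}

\begin{lemma}\label{lem:gap}
There are numbers $3a/4<a_1<a_2<a$ such that $\int K\,d\rho\notin[a_1,a_2]$ for every ergodic self-joining $\rho$ of order two.
\end{lemma}

\begin{proof}
Choose $m$ with $\sum_{i>m}\|g_i\|^2<a/4$. If $\int K\,d\rho>3a/4$, then $\int g_i\otimes g_i\,d\rho>a/(2m)$ for some $i\le m$. By Corollary~\ref{cor:finite} there are finitely many such $\rho$.
\end{proof}

\subsection{The profile of two points in the base}

At stage $n$, let $\omega=(y,y',w)$ have law $\mu_n\otimes\mu_n\otimes\mu$. Given an integer $k=k_n$, the \emph{profile} of $\omega$ is the sequence
\[
D(s):=\avg_{0\le i<k}K(T^{s+i}y,T^{s+i}y'),\qquad s\in\ZZ .
\]
It starts near $a$, then decreases on average, and it avoids $[a_1,a_2]$.

\begin{lemma}\label{lem:profile}
After passing to a subsequence of towers, there are an integer $L\ge1$ and integers $k_n\to\infty$, $k_n=o(h_n)$, such that
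\begin{itemize}
\item[(a)] $\avg_{0\le s<h}\EE|D(s)-a|\to0$;
\item[(b)] $\limsup_n\avg_{0\le s<Lh}\EE D(s)\le a/2$;
\item[(c)] $\avg_{0\le s<Lh}\PP\bigl(D(s)\in[a_1,a_2]\bigr)\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
We check (a) and (b) for any $k_n\to\infty$ with $k_n=o(h_n)$. By~\eqref{eq:tower} for the map $y\mapsto V_y$, we have $\avg_{0\le s<h}\EE\|V_{T^sy}-V_{T^sy'}\|\to0$. So in (a) we may replace $y'$ by $y$. Since $\int K(y,y)\,d\mu=a$, the ergodic theorem and~\eqref{eq:dom} give (a).

For (b), note that $\EE K(T^sy,T^sy')=\sum_i(\int\hat T^sg_i\,d\mu_n)^2$. The quantity
\[
\avg_{0\le s<Lh}\Bigl(\int\hat T^sg\,d\mu_n\Bigr)^2
\]
is at most $\|g\|^2/\beta$ by~\eqref{eq:dom}. If $g$ has density at most $M$, it is at most $M/(L\beta)$ by~\eqref{eq:frame}. In view of~\eqref{eq:gi}, $\avg_{0\le s<Lh}\EE K(T^sy,T^sy')$ tends to $0$ as $L\to\infty$, uniformly in $n$. Fix $L$ making it at most $a/2$. Averaging over $i<k$ changes it by $O(k/h)$.

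For (c), let $R_n$ be the law of $(T^sy,T^sy')$ with $s$ uniform in $[0,Lh)$. Its marginals are at most $\mu/\beta$. Give $X$ a compact metric topology generating its Borel sets, and pass to a subsequence such that $R_n\to R$ weakly. By the bound on the marginals, $\int g\otimes g'\,dR_n\to\int g\otimes g'\,dR$ for all $g,g'\in L^2(\mu)$. Hence $R$ is invariant. Its marginals are absolutely continuous and invariant, so $R$ is a self-joining.

Let $K_k:=\avg_{0\le i<k}\hat T^iK$. For fixed $k$, \eqref{eq:gi} shows that $K_k$ can be approximated by continuous functions in $L^1(R)$ and in $L^1(R_n)$, uniformly in $n$. So its law under $R_n$ converges to its law under $R$, and
\[
\limsup_nR_n\bigl(K_k\in[a_1,a_2]\bigr)\le R\bigl(K_k\in[a_1,a_2]\bigr).
\]
As $k\to\infty$, $K_k$ converges $R$-almost everywhere to the integral of $K$ over the ergodic component. By Lemma~\ref{lem:gap} the right side tends to $0$. Thus (c) holds if $k_n$ grows slowly enough.
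\end{proof}

\subsection{Reading the profile along the tower}

We add to $\omega$ a point $x$ of law $\mu_n$ and an integer $t$ uniform in $[-h,Lh)$, all three independent. Then we draw $x'$ from $Q_{T^t\omega}(x,\cdot)$.

Let $R_n'$ be the law of $(T^sy,T^sy')$ with $s$ uniform in $[-h,(L+1)h)$. Its marginals are at most $\mu/\beta$. If $\tau$ is uniform in $[0,h)$ and independent of the rest, the law of $(\tau,t+\tau)$ is at most twice the uniform law on $[0,h)\times[-h,(L+1)h)$. Using~\eqref{eq:dom}, and then (Q1) and (Q2), we obtain
\begin{equation}\label{eq:dom2}
\operatorname{law}(T^\tau x,T^{t+\tau}\omega)\le\frac2\beta\,\mu\otimes R_n'\otimes\mu,
\qquad
\operatorname{law}(T^\tau x')\le\frac2\beta\,\mu .
\end{equation}

Put $B(j):=f_{n,j}$ for $0\le j<h$, and $B(j):=0$ otherwise. The local correlation of an orbit with the word $B$ at time $\tau\in\ZZ$ is the function
\[
c_\tau:=\avg_{0\le i<k}B(\tau+i)\,\hat T^{\tau+i}f .
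\]
It satisfies $|c_\tau|\le1$ and $|c_{\tau+1}-c_\tau|\le2/k$, and it vanishes unless $-k<\tau<h$. It does not depend on $t$. Nevertheless it recovers every translate of the profile.

\begin{lemma}\label{lem:read}
We have
\[
\avg_{0\le\tau<h}\EE\,\bigl|Q_{T^t\omega}c_\tau(x)-D(t+\tau)\bigr|\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
By (Q2),
\[
Q_{T^t\omega}c_\tau(x)=\avg_{0\le i<k}B(\tau+i)\,Q_{T^{t+\tau+i}\omega}f(T^{\tau+i}x).
\]
By~\eqref{eq:tower} and $k=o(h)$, replacing $B(\tau+i)$ by $f(T^{\tau+i}x)$ costs $o(1)$ on average. Put $G_{y,y'}(x,w):=f(x)Q_\omega f(x)-K(y,y')$. By~\eqref{eq:dom2} it suffices to prove
\begin{equation}\label{eq:wm}
\int\Bigl\|\avg_{0\le i<k}\hat T^iG_{T^iy,T^iy'}\Bigr\|_{L^2(\mu^{\otimes2})}\,dR_n'(y,y')\longrightarrow0 .
\end{equation}

The operator $A_y\psi(x,w):=\int\psi(w,z)\,\lambda(dz\mid x,y,w)$ is a contraction of $L^2(\mu^{\otimes2})$ for almost every $y$. By~\eqref{eq:K}, $G_{y,y'}$ is $f\cdot A_yV_{y'}$ minus its mean. Fix $\eps>0$. For $y'$ outside a set of measure $\eps$, the vector $V_{y'}$ is within $\eps$ of a fixed finite set $\{\psi_j\}$. For $y$ outside a set of measure $\eps$, all the vectors $A_y\psi_j$ are within $\eps$ of another finite set. Hence there is a finite set $\mathcal G$ of functions of mean zero such that $G_{y,y'}$ is within $2\eps$ of $\mathcal G$ whenever $y$ and $y'$ avoid a set of measure $2\eps$.

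For $\chi\in\mathcal G$ and any coefficients $|b_i|\le1$, weak mixing of $T\times T$ gives
\[
\Bigl\|\avg_{0\le i<k}b_i\hat T^i\chi\Bigr\|^2\le\avg_{0\le i,j<k}|\hat\sigma_\chi(i-j)|\longrightarrow0 .
\]
In~\eqref{eq:wm}, sort the indices $i$ according to the approximating element of $\mathcal G$. The expected proportion of indices left over is at most $4\eps/\beta$, and $|G_{y,y'}|\le2$. So the upper limit in~\eqref{eq:wm} is at most $2\eps+8\eps/\beta$.
\end{proof}

\subsection{Points correlated with the tower}

Let $r:=\avg_{0\le\tau<h}|c_\tau|$. Because of the absolute values, \eqref{eq:frame} says nothing directly about the set where $r$ is large. We control this set by applying Lemma~\ref{lem:host} to products of translates of $\varphi$. Passing to a subsequence, we assume that the law of $r(x')$ converges weakly.

\begin{lemma}\label{lem:ball}
For every $\eps>0$ there are a constant $C$, sets $\Omega_n\subset X$ with $\mu(\Omega_n)\le C/h_n$, and numbers $\eps_n\to0$, such that
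\[
\limsup_n\PP\bigl(r(x')>\eps_n,\ x'\notin\Omega_n\bigr)\le\eps .
\]
\end{lemma}

\begin{proof}
Choose $\eta>0$ such that the limit law gives $(0,\eta]$ mass at most $\eps/2$. If $\eps_n\to0$ slowly enough, then $\limsup_n\PP(\eps_n<r(x')\le\eta)\le\eps/2$. It remains to treat the event $r(x')>\eta$.

By weak mixing, there is $m$ with $\avg_{0\le i,j<m}|\hat\sigma_\varphi(i-j)|\le\eta^2/6$. Define $c^{(m)}_\tau$ like $c_\tau$, with $m$ in place of $k$. Since $c_\tau$ is within $2m/k$ of $\avg_{0\le i<k}c^{(m)}_{\tau+i}$, we have $r\le\avg_{0\le\tau<h}|c^{(m)}_\tau|+2m/k$. Thus, for large $n$,
\begin{equation}\label{eq:square}
r>\eta\quad\Longrightarrow\quad\avg_{0\le\tau<h}\bigl(c^{(m)}_\tau\bigr)^2>\eta^2/2 .
\end{equation}
By Lemma~\ref{lem:host}, the functions $\psi_{ij}:=J_1^*(\hat T^i\varphi\cdot\hat T^j\varphi)-\hat\sigma_\varphi(i-j)$ belong to $\Hac$. Since $f=J_1^*\varphi$, the conditional Jensen inequality gives
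\begin{align}
\bigl(c^{(m)}_\tau\bigr)^2
&\le\hat T^\tau J_1^*\Bigl[\Bigl(\avg_{0\le i<m}B(\tau+i)\hat T^i\varphi\Bigr)^2\Bigr]\notag\\
&\le\frac{\eta^2}6+\avg_{0\le i,j<m}B(\tau+i)B(\tau+j)\,\hat T^\tau\psi_{ij}.\label{eq:jensen}
\end{align}
Choose functions $\psi'_{ij}$, all of density at most some $M$, with $\|\psi_{ij}-\psi'_{ij}\|\le\eps\beta\eta^2/24$. Put
\[
Z:=\avg_{\tau,i,j}B(\tau+i)B(\tau+j)\,\hat T^\tau\psi'_{ij},
\qquad
Z':=\avg_{\tau,i,j}\hat T^\tau|\psi_{ij}-\psi'_{ij}|,
\]
where $0\le\tau<h$ and $0\le i,j<m$. By~\eqref{eq:frame}, $\|Z\|^2\le M/h$. So $\Omega_n:=\{Z>\eta^2/6\}$ has measure at most $36M/(\eta^4h)$. If $r(x')>\eta$ and $x'\notin\Omega_n$, then \eqref{eq:square} and \eqref{eq:jensen} force $Z'(x')>\eta^2/6$. By~\eqref{eq:dom2}, $\EE Z'(x')\le\eps\eta^2/12$, so this event has probability at most $\eps/2$.
\end{proof}

\subsection{The profile as a convolution}

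\begin{prop}\label{prop:rank}
A weakly mixing automorphism of positive local rank has no exotic self-joining.
\end{prop}

\begin{proof}
We derive a contradiction from the preceding lemmas. Put $\delta:=1/(100(L+1))$ and apply Lemma~\ref{lem:ball} with $\eps:=a\delta/(30N)$. Let $W_n:=\{r>\eps_n\}\setminus\Omega_n$ and
\[
p(\omega,t):=\mu_n\{x:Q_{T^t\omega}(x,W_n)>0\}.
\]
By (Q3), $\EE p\le N\,\PP(x'\in W_n)$. So the set of $\omega$ with $\avg_tp(\omega,t)>\delta$ has probability at most $a/30+o(1)$. By Lemma~\ref{lem:profile}(b) and $D\ge-1$, the inequality $\avg_{0\le s<Lh}D(s)\le5a/8$ has probability at least $a/13-o(1)$. For large $n$ we can therefore fix $\omega=\omega_n$ such that
\[
\avg_{-h\le t<Lh}p(\omega,t)\le\delta,\qquad\avg_{0\le s<Lh}D(s)\le5a/8 .
\]
By Markov's inequality we can also require that the quantities in Lemma~\ref{lem:profile}(a), Lemma~\ref{lem:profile}(c) and Lemma~\ref{lem:read}, conditioned on $\omega=\omega_n$, tend to $0$. From now on $D$ is a deterministic sequence.

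We first choose a window. The set $\{D<a_1\}$ has density at least $a/14$ in $[0,Lh)$, and density $o(1)$ in $[0,\ell)$. Moving an interval of length $\ell$ by one step changes the density in it by at most $1/\ell$. So there are intervals $I_n=[s_0,s_0+\ell)\subset[0,Lh)$ in which the densities of the three sets
\begin{equation}\label{eq:three}
\{D<a_1\},\qquad\{a_1\le D\le a_2\},\qquad\{D>a_2\}
\end{equation}
tend respectively to $a/20$, $0$ and $1-a/20$.

Next we approximate $D$ on $I_n$. Let $\mathcal T$ be the set of $t\in(s_0-\ell,s_0]$ with $p(\omega,t)\le1/2$. At most $2\delta(L+1)h=h/50$ values of $t$ fail this inequality, so $|\mathcal T|\ge h/4$. For $t\in\mathcal T$, let $F_{n,t}$ be the set of $x\in F_n$ with $Q_{T^t\omega}(x,W_n)=0$. Its measure is at least $\mu(F_n)/2$. Let $\pi_t$ be the density of the law of $x'$ when $x$ is uniform in $F_{n,t}$. By (Q1),
\[
0\le\pi_t\le2h/\beta,\qquad\int\pi_t\,d\mu=1,\qquad\pi_t=0\text{ on }W_n .
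\]
Define
\[
\Phi_n(s):=\avg_{t\in\mathcal T}\int_{\Omega_n}c_{s-t}\,\pi_t\,d\mu .
\]
For $t\in\mathcal T$ we have
\begin{gather*}
\Bigl|\int c_\tau\pi_t\,d\mu-D(t+\tau)\Bigr|\le2\int\bigl|Q_{T^t\omega}c_\tau-D(t+\tau)\bigr|\,d\mu_n,\\
\avg_{0\le\tau<h}\int_{X\setminus\Omega_n}|c_\tau|\,\pi_t\,d\mu\le\eps_n .
\end{gather*}
The pairs $(t,s-t)$ with $t\in\mathcal T$ and $s\in I_n$ lie in $[-h,Lh)\times[0,h)$, and fill a proportion of this rectangle which is bounded below. Hence Lemma~\ref{lem:read} gives
\begin{equation}\label{eq:approx}
\avg_{s\in I_n}|\Phi_n(s)-D(s)|\longrightarrow0 .
\end{equation}

Finally, $\Phi_n$ is supported in an interval which contains $I_n$ and has length at most $h+k+\ell<2h$. We may thus regard it as a function on $\ZZ/2h\ZZ$. Its increments are at most $2/k$. Up to the factor $1/|\mathcal T|$, it is the convolution of the two $L^2(\mu)$-valued sequences $(\ind{\Omega_n}c_\tau)_\tau$ and $(\pi_t)_{t\in\mathcal T}$. The Cauchy--Schwarz inequality and Parseval's identity give
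\begin{align*}
\|\Phi_n\|_A
&\le\frac1{|\mathcal T|}\Bigl(\sum_\tau\|\ind{\Omega_n}c_\tau\|^2\Bigr)^{1/2}\Bigl(\sum_{t\in\mathcal T}\|\pi_t\|^2\Bigr)^{1/2}\\
&\le\frac{(2C)^{1/2}\,(2h|\mathcal T|/\beta)^{1/2}}{|\mathcal T|}\le4\sqrt{C/\beta}.
\end{align*}
By Lemma~\ref{lem:connected}, any limit law of $\Phi_n$ on $I_n$ has connected support. By~\eqref{eq:three} and~\eqref{eq:approx}, such a law charges both $(-\infty,a_1]$ and $[a_2,\infty)$, but not $(a_1,a_2)$. This is a contradiction.
\end{proof}

\section{Products of translates in mixing systems}
\label{sec:products}

\subsection{Two properties of the products}

In this section $T$ is mixing of all orders. Suppose that $\lambda$ is exotic, with $u=\ind A-\mu(A)$ and $\delta:=\Lambda(u,u,u,u)>0$. We abbreviate $\Lambda(b,b,b,b)$ to $\Lambda(b)$. For $\bt=(t_1,\dots,t_m)\in\ZZ^m$, put $b_\bt:=\prod_i\hat T^{t_i}u$.

Many of these products have $\Lambda(b_\bt)$ bounded below. Indeed, for even $m$, Jensen's inequality gives
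\begin{equation}\label{eq:many}
\avg_{\bt\in[0,L)^m}\Lambda(b_\bt)=\int\Bigl(\avg_{0\le t<L}\hat T^tu^{\otimes4}\Bigr)^md\lambda\ge\delta^m .
\end{equation}
The next lemma makes them almost orthogonal.

\begin{lemma}\label{lem:isolated}
For every $m$ and $\theta>0$ there is $g$ such that $|\int b_\bt\,d\mu|\le\theta$ whenever one entry of $\bt\in\ZZ^m$ is at distance more than $g$ from all the others.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $g\to\infty$. Along a subsequence, each difference $t_i-t_j$ is constant or tends to $\pm\infty$. By mixing of all orders, the integral converges to the product of the integrals over the resulting clusters. One factor is $\int u\,d\mu=0$.
\end{proof}

\subsection{Finite spectral multiplicity}

\begin{prop}\label{prop:mult}
If $T$ is mixing of all orders and the absolutely continuous part of its spectrum has multiplicity at most $d<\infty$, then $T$ has no exotic self-joining.
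\end{prop}

\begin{proof}
Suppose that it has one. By~\eqref{eq:many} with $m=2$, there are positive integers $k_i$ with $k_{i+1}-k_i\to\infty$ and $\Lambda(u\cdot\hat T^{k_i}u)\ge\delta^2/2$. Let $v_i$ be $u\cdot\hat T^{k_i}u$ minus its mean. The means tend to $0$, so $\Lambda(v_i)\ge\kappa:=\delta^2/3$ for large $i$. Also $\|v_i\|\le1$.

Consider the points $0,k,j,j+k'$ with $k,k'>g$. If $|j|>g$, the leftmost one is at distance more than $g$ from the others. If $|j|\le g$ and $k'-k>2g$, the same is true of the rightmost one. So Lemma~\ref{lem:isolated} gives:
\begin{itemize}
\item[(i)] for each $\theta>0$ there is $g$ such that $|\hat\sigma_{v_i}(j)|\le\theta$ for all $|j|>g$ and all large $i$;
\item[(ii)] $\sup_j|\langle\hat T^jv_i,v_{i'}\rangle|\to0$ as $i,i'\to\infty$ with $i\ne i'$.
\end{itemize}

We first show that large spectral densities contribute little to $\Lambda(v_i)$. Write $v=v_i$. Let $E_j\subset\TT$ be the set where the density of the absolutely continuous part of $\sigma_v$ lies in $[2^j,2^{j+1})$. Let $v^{(j)}\in\Hac$ be the corresponding spectral component of $v$, and put $m_j:=\|v^{(j)}\|^2$. Then $\sum_jm_j\le1$ and $\mathrm{Leb}(E_j)\le2^{-j}m_j$. Since $J_1$ intertwines the Koopman operators,
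\[
\Lambda(v^{(j_1)},v^{(j_2)},v^{(j_3)},v)^2\le m_{j_1}\,\bigl(\sigma_{v^{(j_2)}}*\sigma_{v^{(j_3)}}*\sigma_v\bigr)(E_{j_1}).
\]
By (i) and Parseval's identity, the Fourier coefficients of this convolution have absolute sum at most $2g+1+2\theta\,2^{(j_2+j_3)/2}$. This bounds its density, so
\[
|\Lambda(v^{(j_1)},v^{(j_2)},v^{(j_3)},v)|\le m_{j_1}2^{-j_1/2}\bigl(\sqrt{2g+1}+\sqrt{2\theta}\;2^{(j_2+j_3)/4}\bigr).
\]
The same bound holds with the roles of $j_1,j_2,j_3$ permuted on the right. We use it with the largest index in the role of $j_1$. For $v^+:=\sum_{j\ge j_0}v^{(j)}$, where $j_0\ge0$, summation gives
\[
|\Lambda(v^+,v^+,v^+,v)|\le3\sqrt{2g+1}\,\sup_{j\ge j_0}\frac{(j+1)^2}{2^{j/2}}+\frac{3\sqrt{2\theta}}{(1-2^{-1/4})^2}.
\]
Choose $\theta$, then $g$, then $j_0$, so that this is at most $\kappa/2$ for all large $i$.

The projection of $v$ on $\Hac$ is $v^++v^-$, where $v^-$ has density at most $M:=2^{j_0}$. By Lemma~\ref{lem:host}, we may substitute it for $v$ in the first three arguments of $\Lambda(v)$. So $\Lambda(v)-\Lambda(v^+,v^+,v^+,v)$ is a sum of three values of $\Lambda$, each with $v^-$ among its first three arguments, $v$ as its last, and all arguments of norm at most $1$. One of them is at least $\kappa/6$. Pass to a subsequence and permute the first three coordinates of $\lambda$ so that $v^-$ is the second argument. We obtain vectors
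\[
z_i=v_i^-\otimes v_i'\otimes v_i,\qquad\|v_i'\|\le1,\qquad\|J_1^*z_i\|\ge\kappa/6 .
\]

Take $p$ of these vectors, with distinct indices tending to infinity. Let $Z(\alpha)$ be the $p\times p$ matrix of their cross-spectral densities. Its diagonal entries are at most $M$. By~\eqref{eq:frame} and (ii), for $i\ne i'$,
\[
\int_\TT|Z_{ii'}|^2=\sum_j\langle\hat T^jz_i,z_{i'}\rangle^2\le M\sup_j\langle\hat T^jv_i,v_{i'}\rangle^2\longrightarrow0 .
\]
Let $Z'(\alpha)$ be the analogous matrix for the vectors $J_1^*z_i\in\Hac$. Almost everywhere it has rank at most $d$, and $0\le Z'\le Z$ because $J_1^*$ is an intertwining contraction. Hence
\[
\frac{p\kappa^2}{36}\le\int_\TT\operatorname{tr}Z'\le d\int_\TT\|Z\|\le dM+o(1).
\]
This is false for $p>36dM/\kappa^2$.
\end{proof}

\subsection{Polynomial complexity}

We say that $T$ has \emph{polynomial complexity} if each measurable set $A$ has an exponent $d$ with the following property. For every $\eps>0$ there are arbitrarily large $L$ such that $X$ is covered, up to measure $\eps$, by at most $L^d$ balls of radius $\eps$ for the pseudometric
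\[
\avg_{0\le t<L}|\ind A(T^tx)-\ind A(T^tx')| .
\]
This holds when the slow entropy of Katok and Thouvenot~\cite{KT}, in the polynomial scale, is finite. For example, it holds for a diffeomorphism of a compact manifold such that $\|DT^n\|_\infty$ grows at most polynomially, because the numbers of Bowen balls needed to cover the manifold then grow polynomially with a fixed exponent.

\begin{prop}\label{prop:poly}
If $T$ is mixing of all orders and has polynomial complexity, then $T$ has no exotic self-joining.
\end{prop}

\begin{proof}
Suppose that it has one, and let $d$ be the exponent of the set $A$ which defines $u$. Fix an even integer $m>2d$, and put $\kappa:=\delta^m/4$ and $\theta:=\kappa^2$. Let $g$ be given by Lemma~\ref{lem:isolated} for $2m$ and $\theta/2$.

Take $\eps$ small and $L$ as in the definition. The covering yields a partition with at most $L^d+1$ atoms. Let $H$ be the space of functions constant on them. For $0\le t<L$, define $u_t\in H$ by evaluating $\hat T^tu$ at the centre of the relevant ball, with the value $0$ on the uncovered set. Then $|u_t|\le1$ and $\avg_t\|u_t-\hat T^tu\|^2\le2\eps$. The functions $\tilde b_\bt:=\prod_iu_{t_i}\in H$ satisfy $\avg_\bt\|\tilde b_\bt-b_\bt\|\le m\sqrt{2\eps}$.

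By~\eqref{eq:many}, $\Lambda(b_\bt)\ge2\kappa$ for a proportion at least $2\kappa$ of the tuples in $[0,L)^m$. If $\eps$ is small and $L$ is large, at least $\kappa L^m$ of them also satisfy $\|\tilde b_\bt-b_\bt\|\le\theta/4$ and have entries more than $g$ apart. Select among these greedily. After each choice, discard the tuples all of whose entries are within $g$ of some entry of the chosen one; there are at most $(m(2g+1))^m$ of them. We obtain a set $\mathcal I$ with $|\mathcal I|\ge cL^m$, where $c>0$ does not depend on $L$. For distinct $\bt,\bt'\in\mathcal I$,
\begin{equation}\label{eq:family}
\Lambda(\tilde b_\bt)\ge\kappa,\qquad|\langle\tilde b_\bt,\tilde b_{\bt'}\rangle|\le\theta .
\end{equation}

We now improve the orthogonality by taking tensor powers. Order the variables of $J_1f$ as $(y,w,z)$ and those of $J_4f$ as $(y,w,x)$. Apply $J_1$ and $J_4$ alternately to the last tensor factor, $n$ times each. This defines a contraction $P_n:L^2(\mu)\to L^2(\mu)^{\otimes(4n+1)}$. For $\|b\|\le1$, define an operator $S_b$ by $\langle S_bf,f'\rangle=\Lambda(f,b,b,f')$. By H\"older's inequality for the spectral measure of $S_b^*S_b$,
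\begin{equation}\label{eq:chain}
\langle P_nb,b^{\otimes(4n+1)}\rangle=\langle(S_b^*S_b)^nb,b\rangle\ge\|S_bb\|^{2n}\ge\Lambda(b)^{2n}.
\end{equation}

Let $n$ be the least integer with $|\mathcal I|\theta^{4n}\le1$, and put $z_\bt:=\tilde b_\bt^{\otimes(4n+1)}$. By~\eqref{eq:family}, the Gram matrix of $(z_\bt)_{\bt\in\mathcal I}$ has norm at most $2$. By~\eqref{eq:chain}, the projection of $P_n^*z_\bt$ on $H$ has norm at least $\kappa^{2n}$. If $(e_j)$ is an orthonormal basis of $H$, we deduce that
\[
|\mathcal I|\,\kappa^{4n}\le\sum_j\sum_{\bt\in\mathcal I}\langle P_ne_j,z_\bt\rangle^2\le2(L^d+1).
\]
By the choice of $n$, $\kappa^{4n}=\theta^{2n}\ge\theta^2|\mathcal I|^{-1/2}$. Thus $\theta^2c^{1/2}L^{m/2}\le2(L^d+1)$, which fails for large $L$.
\end{proof}

\section{Pairwise independent joinings}
\label{sec:main}

\begin{theo}\label{thm:main}
Assume that $T$ satisfies one of the following conditions:
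\begin{enumerate}
\item $T$ is weakly mixing and has positive local rank;
\item $T$ is mixing of all orders, and the absolutely continuous part of its spectrum has bounded multiplicity;
\item $T$ is mixing of all orders and has polynomial complexity.
\end{enumerate}
Then $T$ is PID. Moreover, every pairwise independent joining of $T$ with two arbitrary automorphisms is the product measure.
\end{theo}

\begin{proof}
By Proposition~\ref{prop:rank}, \ref{prop:mult} or~\ref{prop:poly}, $T$ has no exotic self-joining. Apply Lemma~\ref{lem:reduction}.
\end{proof}

Gutman, Huang, Shao and Ye~\cite{GHSY} proved that the multiple ergodic averages of a weakly mixing PID automorphism converge almost everywhere to the product of the integrals. This gives our first application.

\begin{corollary}
Let $T$ be weakly mixing of positive local rank, for instance any weakly mixing interval exchange or primitive substitution system. Then for all $f_1,\dots,f_r\in L^\infty(\mu)$ and almost every $x$,
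\[
\frac1N\sum_{n=0}^{N-1}f_1(T^nx)f_2(T^{2n}x)\cdots f_r(T^{rn}x)\xrightarrow[N\to\infty]{}\prod_{i=1}^r\int f_i\,d\mu .
\]
\end{corollary}

The second application returns to weak limits of powers. It answers, in positive local rank, the question of multiple mixing along sequences raised in~\cite[\S1]{Ry24}. Let $\Theta$ be the orthogonal projection on the constants.

\begin{corollary}
Let $T$ be weakly mixing of positive local rank. Let $(k^1_j),\dots,(k^r_j)$ be sequences of integers such that $\hat T^{k^i_j-k^{i'}_j}\to\Theta$ weakly whenever $i\ne i'$. Then for all measurable sets $A_1,\dots,A_r$,
\[
\mu\bigl(T^{-k^1_j}A_1\cap\dots\cap T^{-k^r_j}A_r\bigr)\xrightarrow[j\to\infty]{}\mu(A_1)\cdots\mu(A_r).
\]
\end{corollary}

\begin{proof}
The laws of $(T^{k^1_j}x,\dots,T^{k^r_j}x)$ lie in the compact set of self-joinings of order $r$. Each limit point is pairwise independent, so it is the product measure by Theorem~\ref{thm:main}.
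\end{proof}

\end{document}
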